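\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[theorem]{Definition}
\newtheorem*{remark}{Remark}

\def\Q{\mathbb Q}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\PP{\mathbb P}
\def\OO{\mathcal O}
\def\Qbar{\overline{\Q}}
\def\Gal{\mathrm{Gal}}
\def\GL{\mathrm{GL}}
\def\PSL{\mathrm{PSL}}
\def\sech{\operatorname{sech}}

\begin{document}
\title{Smooth Proper Schemes over $\Z$:\\ Cohomology through Degree Six}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a smooth proper scheme over $\Z$ has $h^{i,j}=0$ whenever
$i\ne j$ and $i+j\le 6$. Fontaine and Abrashkin proved this for $i+j\le 3$.
More generally, an irreducible $2$-adic representation of $\Gal(\Qbar/\Q)$ which is
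unramified outside $2$ and crystalline, with Hodge--Tate weights in an interval of
length $6$, is a power of the cyclotomic character. We do not assume the GRH.
Degree six is out of range of the classical discriminant bounds, and there we use the
zero-free half-plane for Dedekind zeta functions recently obtained by B.~Liu.
\end{abstract}

\section{Introduction.}

There is no nonzero abelian variety over $\Q$ with good reduction at every prime
\cite{F1}. Thus a smooth proper scheme $X/\Z$ has no cohomology in degree one.
Put $h^{i,j}=\dim H^j(X_{\Q},\Omega^i)$. The next two degrees are covered by the
following theorem \cite{F2,Ab}.

\begin{theorem}[Fontaine, Abrashkin]\label{thm:FA}
If $X$ is smooth and proper over $\Z$, then $h^{i,j}=0$ for $i\neq j$ and $i+j\le 3$.
\end{theorem}

On the GRH, Abrashkin's argument extends to degree $4$. Much more is expected. The
standard conjectures on $L$-functions, together with the explicit formula, predict
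the same vanishing for $i+j\le 10$ (Mestre \cite{Me}; see also \cite{ChL}). In degree
$11$, Ramanujan's form $\Delta$ occurs in the cohomology of the stack
$\overline{\mathcal M}_{1,11}$. In this paper we establish the prediction through
degree $6$.

\begin{theorem}\label{thm:galois}
Let $V$ be a continuous finite-dimensional $\Q_2$-representation of $\Gal(\Qbar/\Q)$,
unramified outside $2$ and crystalline at $2$. Suppose that its Hodge--Tate weights
lie in an interval of length $6$. Then every irreducible subquotient of $V$ is
isomorphic to $\Q_2(k)$ for some $k\in\Z$.
\end{theorem}

\begin{theorem}\label{thm:main}
Let $X$ be smooth and proper over $\Z$. Suppose that $n\le 6$, or more generally that
$h^{i,j}=0$ whenever $i+j=n$ and $|i-j|>6$. Then $H^n(X_{\Qbar},\Q_2)$ is zero for $n$
odd, and is a direct sum of copies of $\Q_2(-n/2)$ for $n$ even. In particular,
$h^{i,j}=0$ for $i\ne j$ and $i+j\le 6$.
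\end{theorem}

In section~\ref{sec:schemes} we deduce that the number of points of $X$ over $\F_q$
is a polynomial in $q$ when $X$ has relative dimension at most $6$. We also answer,
in small dimensions, the question of Chenevier \cite{Ch} whether a hypersurface of
degree at least $3$ can be smooth over $\Z$. His results cover a far larger range,
but assume the Hasse--Weil conjecture.

One of our inputs is very recent. It is a weak form of \cite[Theorem 17.1]{Liu},
which carries over to all number fields the quasi-Riemann hypothesis proved in
\cite{OAI} for $\Q$ and $\Q(\sqrt{-3})$ with boundary $7/8$.

\begin{theorem}[Liu]\label{thm:Liu}
The Dedekind zeta function of a number field has no zero with
$\mathrm{Re}\,s>11/12$.
\end{theorem}

Both \cite{Liu} and \cite{OAI} are preprints, and we use Theorem~\ref{thm:Liu} as a
black box. It enters only through Lemma~\ref{lemma:degree}, and it is not needed for
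intervals of length at most $5$. Degrees $7$ to $10$ are not settled here.

Let us recall how Theorem~\ref{thm:FA} is proved. Given a crystalline representation
with weights in $[-r,0]$, one takes a prime $p>r+1$, so that Fontaine--Laffaille theory
applies. The field cut out by the reduction modulo $p$ then has root discriminant less
than $p^{1+r/(p-1)}$. The bounds of Odlyzko identify this field, and a computation of
extension groups leads back to characteristic zero. For $r=4$ one needs $p\ge7$, and
$7^{5/3}=25.6\ldots$ already exceeds the limit $22.38\ldots$ of the classical
unconditional bounds. For $r=6$ the best available value is $11^{8/5}=46.3\ldots$,
which exceeds even the limit $44.76\ldots$ under the GRH.

We work instead with $p=2$, and this raises two difficulties. The first concerns
ramification. Bounds outside the Fontaine--Laffaille range were given by Caruso and
T.~Liu \cite{CaL} and, using Wach modules, by \v{C}oupek \cite{Co}. For $p=2$ and
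$4\le r\le 7$, \v{C}oupek's theorem bounds the root discriminant by $32$, which is too
large. We also use Wach modules, and improve this to $2^{3+r/4}$. For $r=6$ the value
is $22.62\ldots$, and Theorem~\ref{thm:Liu} raises the limit of the discriminant bounds
past it.

The second difficulty is that all powers of the cyclotomic character are congruent
modulo $2$. So the triviality of the residual constituents says little by itself;
indeed, it holds for $\Delta$. We distinguish the constituents by the degrees of their
Wach modules, and choose a lattice which is extremal for these degrees. Passing to an
isogenous object to improve a local invariant is a technique of Brumer and Kramer
\cite{BK}, and Calegari \cite{Ca} works with an extremal member of an isogeny class.
Our version is Langton's argument \cite{La}, applied to slopes of the kind studied by
Fargues \cite{Fa} and by Levin and Wang-Erickson \cite{LW}. It reduces the problem to a
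calculation in dimension two.

\subsection{Notation.}

Fix an embedding $\Qbar\hookrightarrow\Qbar_2$, and let $G_2=\Gal(\Qbar_2/\Q_2)$. The
cyclotomic character $\chi$ has Hodge--Tate weight $1$. ``Unramified outside $2$''
imposes no condition at infinity. Put $K_\infty=\Q_2(\mu_{2^\infty})$,
$H=\Gal(\Qbar_2/K_\infty)$ and $\Gamma=G_2/H$. Let $\iota,\gamma\in\Gamma$ be the
elements with $\chi(\iota)=-1$ and $\chi(\gamma)=5$.

Let $\OO=\F_2[[\pi]]$ and $E=\F_2((\pi))$, and let $v$ be the valuation of
$E^{\mathrm{sep}}$ with $v(\pi)=1$. The valuation of a vector is the least valuation of
its entries. We identify $E$ with the field of norms of $K_\infty/\Q_2$. Thus $G_2$
acts on $E^{\mathrm{sep}}$, and $H=\Gal(E^{\mathrm{sep}}/E)$. On $\Z_2[[\pi]]$ and on
$\OO$ we have $\varphi(\pi)=(1+\pi)^2-1$ and $g(\pi)=(1+\pi)^{\chi(g)}-1$. In
particular, in $E$,
\begin{equation}\label{eq:action}
\iota(\pi^{-1})=\pi^{-1}+1,\qquad \gamma(\pi)=\pi+\pi^4+\pi^5 .
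\end{equation}
We write $D$ for Fontaine's exact functor to $(\varphi,\Gamma)$-modules. If $W$ is
killed by $2$, then $D(W)=(E^{\mathrm{sep}}\otimes W)^H$.

Ramification groups are numbered as in \cite{Se}. For a finite extension $K/\Q_2$, let
$\delta(K)$ be the valuation of its different, normalized so that $2$ has valuation
$1$. For a Galois number field $L$ unramified outside $2$, we define $\delta(L)$ by
completing at a prime above $2$. The root discriminant of $L$ is then $2^{\delta(L)}$.

\section{Wach Modules modulo $2$.}

\subsection{Preliminaries.}

We use the following result of Berger \cite[\S II.1, \S\S III.3--III.4]{Be}, which
builds on work of Wach and Colmez.

\begin{theorem}[Berger]\label{thm:Berger}
Let $V$ be a crystalline representation of $G_2$ with Hodge--Tate weights in $[-r,0]$.
To each stable lattice $T\subset V$ is attached a free $\Z_2[[\pi]]$-module
$N(T)\subset D(T)$, spanned by a basis of $D(T)$ and stable under $\varphi$ and
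$\Gamma$, with the following properties.
\begin{enumerate}
\item The span of $\varphi(N(T))$ contains $(2+\pi)^rN(T)$.
\item $\Gamma$ acts trivially on $N(T)/\pi N(T)$.
\item If $T'\subset T$, then $N(T')=N(T)\cap D(T')$.
\end{enumerate}
\end{theorem}

\begin{df}\label{df:pair}
A \emph{pair of height $r$} is a finite $\F_2[G_2]$-module $W$ together with an
$\OO$-lattice $M\subset D(W)$, stable under $\varphi$ and $\Gamma$, such that:
\begin{enumerate}
\item[(a)] if $A$ is the matrix of $\varphi$ in a basis of $M$, then $\pi^rA^{-1}$ has
entries in $\OO$;
\item[(b)] $(g-1)M\subset\pi M$ for all $g\in\Gamma$;
\item[(c)] $(\gamma-1)M\subset\pi^2M$.
\end{enumerate}
Its \emph{degree} is $\deg W=v(\det A)$. If $W\neq0$, its \emph{slope} is
$\deg W/\dim W$.
\end{df}

\begin{lemma}\label{lemma:pair}
For $T$ as in Theorem~\ref{thm:Berger}, $(T/2T,\,N(T)/2N(T))$ is a pair of height $r$.
\end{lemma}

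\begin{proof}
Only (c) needs proof. Write $N=N(T)$. An element $g\in\Gamma$ acts trivially on
$N/\pi N$, and by $\chi(g)$ on $\pi N/\pi^2N$. Hence, as operators on $N/\pi^2N$,
$$-2(\gamma-1)=(\iota-1)(\gamma-1)=(\gamma-1)(\iota-1)=4(\iota-1).$$
Since $N/\pi^2N$ has no $2$-torsion, $\gamma-1=-2(\iota-1)$. This vanishes modulo $2$.
\end{proof}

Let $(W,M)$ be a pair and $S\subset W$ a stable subspace. We give $S$ the lattice
$M_S=M\cap D(S)$, and we give $W/S$ the lattice $M/M_S$. As $M_S$ is a direct summand of
the $\OO$-module $M$, the matrices of $\varphi$ and $\Gamma$ are block triangular in a
suitable basis. So both are pairs of height $r$, and $\deg W=\deg S+\deg W/S$.
Subquotients will always carry these lattices.

Suppose that $M\subset M'$ are two $\varphi$-stable lattices in $D(W)$. Since
$v(\varphi(f))=2v(f)$ for $f\in E$, a change of basis shows that
\begin{equation}\label{eq:degree}
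\deg (W,M)=\deg (W,M')+\mathrm{length}(M'/M)\ \ge\ \deg(W,M').
\end{equation}
Applying this to the map $S/(S\cap S')\to(S+S')/S'$ gives
\begin{equation}\label{eq:submodular}
\deg(S+S')+\deg(S\cap S')\le\deg S+\deg S'.
\end{equation}

\begin{lemma}\label{lemma:isogeny}
Let $S$ be a stable subspace of $W=T/2T$, and let $T'\subset T$ be its preimage. Then
$$0\longrightarrow W/S\stackrel{2}{\longrightarrow}T'/2T'\longrightarrow S
\longrightarrow 0$$
is exact, and the lattices which $W/S$ and $S$ inherit from $T'/2T'$ are those which
they inherit from $W$.
\end{lemma}

\begin{proof}
Put $N=N(T)$, $N'=N(T')$ and $M=N/2N$. By Theorem~\ref{thm:Berger}(3), $N'$ is the
preimage of $M_S$ in $N$. Thus $N'/2N'$ is an extension of $N'/2N=M_S$ by
$2N/2N'\cong M/M_S$, and both of these are free over $\OO$.
\end{proof}

\subsection{Results.}

Theorem~\ref{thm:galois} is a consequence of the following three statements. The first
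is proved in section~\ref{sec:ram}, the second in section~\ref{sec:fields}, and the third
in sections~\ref{sec:two}--\ref{sec:pure}.

\begin{theorem}\label{thm:ram}
Let $4\le r\le 7$, and let $(W,M)$ be a pair of height $r$. Then $G_2^u$ acts trivially
on $W$ for all $u>2+r/4$.
\end{theorem}

\begin{theorem}\label{thm:fields}
Let $L/\Q$ be a finite Galois extension unramified outside $2$. If $G_2^u$ acts
trivially on $L$ for all $u>7/2$, then $\Gal(L/\Q)$ is a $2$-group.
\end{theorem}

\begin{theorem}\label{thm:protwo}
Let $V$ be an irreducible $\Q_2$-representation of $\Gal(\Qbar/\Q)$, unramified outside
$2$ and crystalline at $2$, with Hodge--Tate weights in $[-7,0]$. If the image is a
pro-$2$ group, then $\dim V=1$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:galois}]
The hypotheses pass to subquotients and Tate twists. So we may assume that $V$ is
irreducible, with weights in $[-6,0]$. Let $T$ be a stable lattice. By
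Lemma~\ref{lemma:pair} and Theorem~\ref{thm:ram}, the field cut out by $T/2T$ satisfies
the hypothesis of Theorem~\ref{thm:fields}. Hence Galois acts on $T/2T$ through a
$2$-group, and on $T$ through a pro-$2$ group. By Theorem~\ref{thm:protwo}, $V$ is a
character. Being crystalline, it agrees on inertia at $2$ with some $\chi^k$. Then
$V(-k)$ is unramified at every prime, and so is trivial.
\end{proof}

\subsection{The Ramification Bound.}\label{sec:ram}

We prove Theorem~\ref{thm:ram}. The idea of detecting ramification by the connected
components of the preimage of a disc is taken from Abbes and Saito \cite{AS}.

Choose a basis $e_i$ of $M$, write $\varphi(e_i)=\sum_j A_{ij}e_j$, and put
$B=\pi^rA^{-1}$. The dual of $W$ is the space of $\OO$-linear maps
$f:M\to E^{\mathrm{sep}}$ commuting with $\varphi$, with the action
$(gf)(e)=g(f(g^{-1}e))$. Such an $f$ is determined by the vector $x=(f(e_i))$, which
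satisfies
$$x^{(2)}=Ax,\qquad\text{and hence}\qquad \pi^rx=Bx^{(2)} .$$
Here $x^{(2)}$ is obtained by squaring each entry. These equations show that
\begin{equation}\label{eq:size}
0\le v(x)\le r\qquad\text{if } f\neq0 .
\end{equation}

Fix $u>2+r/4$ and $g\in G_2^u$. For $t>0$, local class field theory gives
$\chi(\Gamma^t)=1+2^{\lceil t\rceil}\Z_2$. Since $u>3$, we have
$\chi(g)\in1+16\Z_2$. Moreover the Herbrand function of $K_\infty/\Q_2$ satisfies
$$w:=\psi_{K_\infty/\Q_2}(u)\ge 1+2+4+8(u-3)>2r-1 .$$

\begin{lemma}\label{lemma:disc}
For every $f$ as above, $v(g(x)-x)>r$.
\end{lemma}

\begin{proof}
Let $E'/E$ be the finite Galois extension cut out by $W|_H$. It is the field of norms
of $K_\infty(W)/\Q_2$. Write its ring of integers as $\OO'=k[[\varpi]]$, let $I$ be the
inertia group of $E'/E$, and put $e=|I|$. By \cite[\S3.3]{Wi}, the Herbrand function of
$K_\infty(W)/\Q_2$ is $\psi_{E'/E}\circ\psi_{K_\infty/\Q_2}$, and it converts the upper
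numbering into the lower numbering defined by the action on $E'$. Thus $g$ fixes $k$,
and
$$v(g\varpi-\varpi)\ge\rho_0:=(\psi_{E'/E}(w)+1)/e .$$

For real $\rho>0$, define a valuation on $\OO'[[Y]]$ by
$v_\rho(\sum a_iY^i)=\min_i(v(a_i)+i\rho)$. Write $\pi=h(\varpi)$ and $x=y(\varpi)$,
where $h$ and the entries of $y$ are power series over $k$. The series
$h(\varpi+Y)-\pi$ has Weierstrass degree $e$, and it vanishes at
$Y=\sigma\varpi-\varpi$ for each $\sigma\in I$. So for $\rho\geq\rho_0$,
$$v_\rho\bigl(h(\varpi+Y)-\pi\bigr)\ \ge\ \sum_{\sigma\in I}
\min\bigl(\rho_0,\,v(\sigma\varpi-\varpi)\bigr)=w+1 .$$
The equality is \cite[IV, \S3, Lemma 3]{Se}.

Let $\xi=y(\varpi+Y)-y(\varpi)$. Regard $A$ as a matrix of power series in $\pi$. Then
$y^{(2)}=A(h)y$ as an identity of power series. Since we are in characteristic $2$, it
follows that
$$\pi^r\xi=B\xi^{(2)}-B\bigl(A(h(\varpi+Y))-A(\pi)\bigr)\,y(\varpi+Y).$$
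Therefore $r+v_\rho(\xi)\ge\min(2v_\rho(\xi),\,w+1)$ for all $\rho\ge\rho_0$. This says
that $v_\rho(\xi)$ avoids the interval $(r,\,w+1-r)$, which is nonempty.

We may assume $\xi\neq0$. Then $v_\rho(\xi)$ is continuous in $\rho$, and it tends to
infinity with $\rho$ because $\xi$ has no constant term. Hence
$v_{\rho_0}(\xi)\ge w+1-r>r$. Now substitute $Y=g\varpi-\varpi$.
\end{proof}

By condition (c) and (\ref{eq:action}), $\gamma-1$ maps $\pi^jM$ into $\pi^{j+2}M$ for
every $j$. So $\gamma^4-1=(\gamma-1)^4$ maps $M$ into $\pi^8M$. Since $5^4$ is a
topological generator of $1+16\Z_2$, the element $g$ acts trivially on $M/\pi^8M$. The
vector attached to $gf$ is thus congruent to $g(x)$ modulo $\pi^8$. As $r<8$,
Lemma~\ref{lemma:disc} shows that the vector attached to $gf-f$ has valuation greater
than $r$. By (\ref{eq:size}), $gf=f$. This proves Theorem~\ref{thm:ram}. \qed

\subsection{Pairs of Dimension Two.}\label{sec:two}

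Let $\Pi$ be the Galois group of the maximal pro-$2$ extension of $\Q$ unramified
outside $2$. The quadratic subfields of this extension are $\Q(i)$ and
$\Q(\sqrt{\pm2})$. So the Frattini quotient of $\Pi$ is $\Gal(\Q(\zeta_8)/\Q)$.

A \emph{global pair} is a finite $\F_2[\Pi]$-module $W$, together with a lattice $M$
making $W|_{G_2}$ a pair of height $7$. For the rest of section~2, ``stable'' means
stable under $\Pi$, and a \emph{flag} is a complete flag of stable subspaces. Since
$\Pi$ is pro-$2$, every chain of stable subspaces extends to a flag. If $W=\F_2e$ has
dimension one, then $M=\pi^a\OO e$, where $a=\deg W$.

\begin{lemma}\label{lemma:two}
Let $W$ be a global pair of dimension two. Let $S$ be a stable line of degree $a$, let
$b=\deg W/S$, and suppose that $a\ge b$. Then one of the following holds.
\begin{enumerate}
\item[(i)] $a=b$, and the field cut out by $W$ is $\Q(i)$.
\item[(ii)] $a=b$, $\Pi$ acts trivially on $W$, and every line has degree $a$.
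\item[(iii)] $a>b$, $\Pi$ acts trivially on $W$, and some line has degree less than $a$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a basis of $W$ with $S=\F_2e_1$ and $ge_2=e_2+\eta(g)e_1$. The homomorphism
$\eta:\Pi\to\F_2$ factors through $\Gal(\Q(\zeta_8)/\Q)$, which is generated by the
images of $\iota$ and $\gamma$. In particular $H$ acts trivially, and
$D(W)=E\otimes W$. So $M$ has a basis
$$m_1=\pi^ae_1,\qquad m_2=\pi^b(e_2+ze_1)$$
with $z\in E$. Put $n=a-b\ge0$. We have
$$\varphi(m_1)=\pi^am_1,\qquad \varphi(m_2)=\pi^bm_2+\pi^{2b-a}(z^2+z)m_1 .$$
The integrality of $A$ and of $\pi^7A^{-1}$ gives $v(z^2+z)\ge a-2b$ and
$v(z^2+z)\ge 2a-b-7$. Adding these, we find
\begin{equation}\label{eq:height}
3n-2v(z^2+z)\le 7 .
\end{equation}
The coefficient of $m_1$ in $(g-1)m_2$ is a unit times $\pi^{-n}(gz-z+\eta(g))$. Hence
conditions (b) and (c) give
\begin{equation}\label{eq:gamma}
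v(\iota z-z+\eta(\iota))\ge n+1,\qquad v(\gamma z-z+\eta(\gamma))\ge n+2 .
\end{equation}

Suppose first that $v(z)=-k<0$. Then (\ref{eq:height}) reads $3n+4k\le7$, and so
$z\in\pi^{-1}+\OO$. By (\ref{eq:action}), we have $v(\gamma z-z)=2$ and
$\iota z-z\equiv1 \pmod\pi$. Now (\ref{eq:gamma}) forces $\eta(\gamma)=0$, $n=0$ and
$\eta(\iota)=1$. This is case (i).

Suppose next that $z\in\OO$. Then $gz\equiv z\pmod \pi$ for all $g$, so $\eta=0$ by
(\ref{eq:gamma}). If $n=0$, then $M=\pi^a\OO\otimes W$, and we are in case (ii). If
$n>0$, replace $e_2$ by $e_1+e_2$ if necessary, so that $z\in\pi\OO$. Then
$$\pi^{a-1}e_2=\pi^{n-1}m_2-(z/\pi)m_1\in M .$$
So the line $\F_2e_2$ has degree less than $a$, which is case (iii).
\end{proof}

\begin{df}
A global pair is \emph{pure of slope $s$} if it has a flag all of whose graded pieces
have degree $s$.
\end{df}

\begin{lemma}\label{lemma:sort}
Let $W\neq0$ be a global pair of slope $s$. If every nonzero stable subspace has slope
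at least $s$, then $W$ is pure.
\end{lemma}

\begin{proof}
For a flag $0=W_0\subset\dots\subset W_d=W$, put $a_i=\deg W_i/W_{i-1}$. Choose the flag
for which $(a_1,\dots,a_d)$ is lexicographically least. If $a_i>a_{i+1}$, then
Lemma~\ref{lemma:two}(iii) applies to $W_{i+1}/W_{i-1}$. It allows us to lower $a_i$ by
changing $W_i$ alone, which is impossible. So $s\le a_1\le\dots\le a_d$. Since the $a_i$
have average $s$, they are all equal to $s$.
\end{proof}

\begin{lemma}\label{lemma:flags}
If $W$ is pure of slope $s$, then the graded pieces of \emph{every} flag have degree
$s$. In particular, every subquotient of $W$ is pure of slope $s$.
\end{lemma}

\begin{proof}
We use induction on $\dim W$. Let $W_1$ be the line in a flag exhibiting purity, and let
$S$ be any stable line. It suffices to show that $\deg S=s$ and that $W/S$ is pure of
slope $s$. This is clear if $S=W_1$.

Otherwise put $P=W_1\oplus S$. By the induction hypothesis for $W/W_1$, the line $P/W_1$
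has degree $s$, and $W/P$ is pure of slope $s$. Since $\Pi$ acts trivially on $P$, we
are in case (ii) of Lemma~\ref{lemma:two}. Hence $S$ and $P/S$ have degree $s$, and
$W/S$ is pure of slope $s$.
\end{proof}

\subsection{Construction of a Pure Lattice.}\label{sec:lattice}

Let $V$ be as in Theorem~\ref{thm:protwo}. For each stable lattice $T$, the reduction
$T/2T$ is a global pair. We call $T$ \emph{pure} if this pair is pure.

\begin{lemma}\label{lemma:langton}
There exists a pure lattice in $V$.
\end{lemma}

\begin{proof}
Let $\mu(T)$ be the least slope of a nonzero stable subspace of $T/2T$. By
(\ref{eq:submodular}), the sum of two stable subspaces of slope $\mu(T)$ again has slope
$\mu(T)$. So there is a largest one, which we call $S(T)$.

The numbers $\mu(T)$ lie in $[0,7]$ and have denominator at most $\dim V$. We may
therefore choose $T$ with $\mu=\mu(T)$ maximal and, subject to this, with $\dim S(T)$
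minimal. Call such a lattice extremal. Put $W=T/2T$ and $S=S(T)$. By
Lemma~\ref{lemma:sort}, it suffices to show that $S=W$. Suppose not.

Let $T_1\subset T$ be the preimage of $S$, and let $R=2T/2T_1\subset T_1/2T_1$. By
Lemma~\ref{lemma:isogeny}, $R$ is isomorphic to $W/S$ as a pair. By the maximality of
$S$, every nonzero stable subspace of $R$ has slope greater than $\mu$. Let $S'$ be a
stable subspace of $T_1/2T_1$, with image $S''$ in $S$. Then (\ref{eq:degree}) gives
$$\deg S'\ \ge\ \deg(S'\cap R)+\deg S''\ \ge\ \mu\dim S',$$
and the last inequality is strict unless $S'\cap R=0$.

It follows that $\mu(T_1)\geq\mu$, so that $\mu(T_1)=\mu$, and that $S(T_1)$ injects
into $S$. By the minimality of $\dim S$, this injection is a bijection. Thus $T_1$ is
again extremal, and the preimage $T_2\subset T_1$ of $S(T_1)$ satisfies $T_2+2T=T_1$.

Repeating the construction, we obtain a strictly decreasing sequence of stable lattices
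$T=T_0\supset T_1\supset T_2\supset\cdots$ with $T_{k+1}+2T_{k-1}=T_k$. Then
$T_k+2T=T_1$ for all $k\ge1$, so no $T_k$ is contained in $2T$. By compactness,
$\bigcap T_k\ne0$. This intersection is stable and has infinite index in $T$. That
contradicts the irreducibility of $V$.
\end{proof}

\subsection{$V$ has Dimension One.}\label{sec:pure}

\begin{lemma}\label{lemma:all}
Every stable lattice in $V$ is pure.
\end{lemma}

\begin{proof}
If $T$ is pure and $T'$ is a stable lattice with $2T\subset T'\subset T$, then $T'$ is
pure by Lemmas~\ref{lemma:isogeny} and~\ref{lemma:flags}. Now let $T$ be the lattice of
Lemma~\ref{lemma:langton}, and let $T'$ be any stable lattice. After scaling,
$T'\subset T$. By induction on $k$, each $T'+2^kT$ is pure, and this lattice is $T'$ for
large $k$.
\end{proof}

Let $c\in\Pi$ be a complex conjugation. Choose a nonzero $x\in V$ with $cx=\pm x$, and
let $T$ be the $\Z_2$-span of the orbit of $x$. Since $V$ is irreducible, $T$ is a stable
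lattice.

Suppose that $\dim V>1$. Then $T/2T$ has a quotient $P$ of dimension two, which is pure
by Lemmas~\ref{lemma:all} and~\ref{lemma:flags}. The image $\bar x$ of $x$ generates $P$
as a $\Pi$-module, so the action on $P$ is nontrivial. By Lemma~\ref{lemma:two}, the
field cut out by $P$ is $\Q(i)$. Thus $c$ acts nontrivially on $P$.

On the other hand, $c$ fixes $\bar x$, and it fixes the stable line of $P$ pointwise.
That line does not contain the generator $\bar x$, so $c$ acts trivially on $P$. This
contradiction proves Theorem~\ref{thm:protwo}. \qed

\medskip

To complete the proof of Theorem~\ref{thm:galois}, it remains to prove
Theorem~\ref{thm:fields}.

\section{Fields Unramified outside $2$.}\label{sec:fields}

We begin with two lower bounds for discriminants. The first is classical. For a totally
imaginary field of degree $n$, Poitou \cite{Po} proves that
$$\frac1n\log|\Delta|\ \ge\ C+\log4\pi-6.8605\,n^{-2/3},$$
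where $C$ is Euler's constant and $C+\log 4\pi=3.10823\ldots$. His bound for totally real
fields is stronger. So for a Galois field $L$ of degree $n$, unramified outside $2$, we
obtain the following values.
\begin{equation}\label{eq:table}
\begin{array}{|c|c|c|c|c|}
\hline
n\ \ge & 60 & 120 & 336 & 1440\\
\hline
\delta(L)\ > & 3.8 & 4.07 & 4.27 & 4.40\\
\hline
\end{array}
\end{equation}
These values never reach $9/2$, however large $n$ is. The second bound removes this
obstacle.

\begin{lemma}\label{lemma:degree}
A number field of degree $n$ and discriminant $\Delta$ satisfies
$$\frac1n\log|\Delta|>3.162-\frac{85.5}{n}.$$
In particular, if $|\Delta|^{1/n}\le2^{9/2}$, then $n<2000$.
\end{lemma}

\begin{proof}
Put $a=5/12$ and $F(x)=e^{-x^2/144}\sech(ax)$, and let
$\Phi(s)=\int_{-\infty}^{\infty}F(x)e^{(s-1/2)x}dx$. Weil's explicit formula
(\cite{Po}, \cite[\S2]{Od}) reads
\begin{align*}
\log|\Delta|={}&n(C+\log8\pi)-n\int_0^\infty\frac{1-F(x)}{2\sinh(x/2)}\,dx
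-4\int_0^\infty F(x)\cosh(x/2)\,dx\\
&+r_1\int_0^\infty\frac{F(x)\,dx}{2\cosh(x/2)}+\sum_\rho\mathrm{Re}\,\Phi(\rho)
+2\sum_{\mathfrak p,\,m\ge1}\frac{\log N\mathfrak p}{N\mathfrak p^{m/2}}
F(m\log N\mathfrak p).
\end{align*}
Here $r_1$ is the number of real places, and $\rho$ runs over the nontrivial zeros of
the zeta function.

By Theorem~\ref{thm:Liu} and the functional equation, the zeros lie in the strip
$|\mathrm{Re}\,s-1/2|\le a$. On the edges of this strip, $\mathrm{Re}\,\Phi$ is the
Fourier transform of a Gaussian, and so is positive. Since $\mathrm{Re}\,\Phi$ is
harmonic and bounded in the strip, it is nonnegative throughout. We may therefore
discard the second line of the formula.

To estimate the first integral, write
$$1-F(x)=\bigl(1-\sech\tfrac x2\bigr)-\bigl(\sech ax-\sech\tfrac x2\bigr)
+\bigl(1-e^{-x^2/144}\bigr)\sech ax .$$
The first term contributes $\log2$. For the second, the concavity of $\tanh$ gives
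$$\frac{\cosh(x/2)}{\cosh ax}=\cosh\frac x{12}+\sinh\frac x{12}\,\tanh ax
\ \ge\ 1+\frac{5x}{72}\tanh\frac x2 .$$
Hence
$$\int_0^\infty\frac{\sech ax-\sech(x/2)}{2\sinh(x/2)}\,dx\ \ge\
\frac5{72}\int_0^\infty\frac{x\,dx}{2\cosh^2(x/2)}=\frac{5\log2}{36}>0.09627 .$$
For the third term, use $1-e^{-t}\le t$, $\sech ax\le2e^{-ax}$, and
$1/(2\sinh(x/2))=\sum_{k\ge0}e^{-(k+1/2)x}$. Its contribution is at most
$$\frac1{36}\sum_{k\ge0}\Bigl(k+\frac{11}{12}\Bigr)^{-3}<\frac{1.53}{36}=0.0425 .$$
Finally, $F(x)\cosh(x/2)\le e^{-x^2/144+x/12}=e^{1/4}e^{-(x-6)^2/144}$, and so
$$4\int_0^\infty F(x)\cosh(x/2)\,dx\le4e^{1/4}(6+6\sqrt\pi)<85.5 .$$
As $3.10823+0.09627-0.0425=3.162$, the first assertion follows. The second holds because
$\frac92\log2<3.1192$ and $85.5/0.0428<2000$.
\end{proof}

Next we need an upper bound for the different.

\begin{lemma}\label{lemma:different}
Let $L/\Q_2$ be a finite Galois extension whose ramification groups $G^u$ are trivial
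for $u>7/2$. Then $\delta(L)<9/2$. If $K\subset L$ is a subfield and $L/K$ has
ramification index $h$, then
$$\frac92-\delta(L)\ \ge\ \frac1h\Bigl(\frac92-\delta(K)\Bigr).$$
\end{lemma}

\begin{proof}
Let $I$ and $J$ be the inertia groups of $L/\Q_2$ and $L/K$, so that $|J|=h$ and $G^u=I$
for $-1<u\le0$. Let $o(u)$ be the number of orbits of $G^u$ on $I/J$. The Artin
conductor of the permutation representation on $I/J$ is $[I:J]\,\delta(K)$
\cite[VI, \S2]{Se}. It is also the integral over $u>-1$ of the codimension of the
$G^u$-invariants. Applying this to $K$ and to $L$, we find
$$\frac92-\delta(K)=\int_{-1}^{7/2}\frac{o(u)}{[I:J]}\,du,\qquad
\frac92-\delta(L)=\int_{-1}^{7/2}\frac{du}{|G^u|}>0 .$$
Every orbit has at least $|G^u|/h$ elements. So $o(u)/[I:J]\le h/|G^u|$.
\end{proof}

Suppose now that Theorem~\ref{thm:fields} is false, and let $L$ be a counterexample of
least degree $n$. Put $G=\Gal(L/\Q)$. By Lemmas~\ref{lemma:degree}
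and~\ref{lemma:different}, $n<2000$. The rest of the argument is of a familiar kind;
compare Harbater \cite{Ha}.

The hypothesis passes to Galois subfields, so every proper quotient of $G$ is a
$2$-group. If $G$ had two minimal normal subgroups, it would embed in a product of
$2$-groups. Hence $G$ has a unique minimal normal subgroup $U$. The quotient $G/U$ is a
$2$-group, and $U$ is not.

\subsection{$U$ Nonabelian.}

Since $n<60^2$, the group $U$ is simple. Its centralizer is normal and does not contain
$U$, so it is trivial. Thus $G/U$ is a $2$-subgroup of $\mathrm{Out}(U)$. From the list
of simple groups of order less than $2000$, the possibilities are as follows.
$$
\begin{array}{|c|c|c|c|c|c|c|}
\hline
U & A_5 & \PSL_2(\F_7) & A_6 & \PSL_2(\F_8) & \PSL_2(\F_{11}) & \PSL_2(\F_{13})\\
\hline
n & 60,\,120 & 168,\,336 & 360,\,720,\,1440 & 504 & 660,\,1320 & 1092\\
\hline
\end{array}
$$
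Let $2^s$ be the order of the wild inertia group at $2$. Then $s\le5$. Moreover $s=3$
implies $n\ge120$, $s=4$ implies $n\ge336$, and $s=5$ implies $n=1440$.

Recall that $\delta(K)<1+\mathrm{ord}_2(e)$ for any $K/\Q_2$ of ramification index $e$
\cite[III, \S6]{Se}. So $\delta(L)<3$ if $s\le2$, and $\delta(L)<4$ if $s=3$. If
$s\ge4$, let $K$ be the subfield of the completion of $L$ fixed by a subgroup of index
$8$ in wild inertia. Then $\delta(K)<4$, and Lemma~\ref{lemma:different} gives
$\delta(L)<9/2-2^{2-s}$. This bound is $4.25$ for $s=4$ and $4.375$ for $s=5$. In each
case we contradict (\ref{eq:table}).

\subsection{$U$ Abelian.}

Here $U$ is an elementary abelian group of odd order. Let $K=L^U$ and $Q=\Gal(K/\Q)$,
which is a quotient of $\Pi$. Since $2$ is totally ramified in $\Q(\zeta_8)$, inertia at
$2$ maps onto the Frattini quotient of $\Pi$, and hence onto $\Pi$. So $K$ has a single
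prime above $2$, with residue field $\F_2$. The local units at this prime form a pro-$2$
group. By local class field theory $L/K$ is unramified, and $\delta(L)=\delta(K)$.

Suppose that $Q$ is abelian. The Kronecker--Weber theorem and the ramification
hypothesis give $K\subset\Q(\zeta_{16})$. Then $L(\zeta_{16})/\Q(\zeta_{16})$ is
unramified and abelian of degree $|U|$. This is impossible, since $\Q(\zeta_{16})$ has
class number one.

Suppose that $Q$ is nonabelian. Then it is not cyclic, so $K$ contains $\Q(\zeta_8)$.
Since $\delta(\Q(\zeta_8))=2$, Lemma~\ref{lemma:different} gives
$$\delta(L)=\delta(K)\le\frac92-\frac{10}{|Q|}.$$
A Sylow $2$-subgroup of $G$ splits it as $U\rtimes Q$. The kernel of the action of $Q$
on $U$ is normal in $G$ and does not contain $U$, so the action is faithful. Thus $U$ is
not cyclic, and $|U|\ge9$. If $|Q|\ge32$, then $|U|\ge25$, because $\GL_2(\F_3)$ has
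order $48$. As $n<2000$, only the following cases remain.
$$
\begin{array}{|c|c|c|c|c|}
\hline
|Q| & 8 & 16 & 32 & 64\\
\hline
n\ \ge & 72 & 144 & 800 & 1600\\
\hline
\delta(L)\ \le & 3.25 & 3.88 & 4.19 & 4.35\\
\hline
\end{array}
$$
Each column contradicts (\ref{eq:table}). This proves Theorem~\ref{thm:fields}, and with
it Theorem~\ref{thm:galois}. \qed

\begin{remark}
If the weights lie in an interval of length $5$, then Theorem~\ref{thm:ram} gives
$\delta(L)<17/4$. In that case (\ref{eq:table}) already shows that $n<336$, so
Theorem~\ref{thm:Liu} is not needed. For length $7$, Theorems~\ref{thm:ram}
and~\ref{thm:protwo} still apply. What is missing is Theorem~\ref{thm:fields} with
$15/4$ in place of $7/2$, which concerns root discriminants up to
$2^{19/4}=26.9\ldots$.
\end{remark}

\section{Schemes over $\Z$.}\label{sec:schemes}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $V=H^n(X_{\Qbar},\Q_2)$. By smooth and proper base change, $V$ is unramified outside
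$2$. By the crystalline comparison theorem \cite{Ts}, it is crystalline at $2$, and the
weight $-i$ has multiplicity $h^{i,n-i}$. So Theorem~\ref{thm:galois} applies, and every
constituent of $V$ has the form $\Q_2(-k)$.

The eigenvalues of geometric Frobenius at $3$ have absolute value $3^{n/2}$ \cite{De},
and so $2k=n$. Thus $V=0$ if $n$ is odd. If $n$ is even, then $V(n/2)$ is crystalline
with all weights zero, and hence is unramified at $2$. By Minkowski's theorem it is
trivial. The assertion about Hodge numbers follows by comparing weights.
\end{proof}

\begin{cor}\label{cor:count}
Let $X$ be smooth and proper over $\Z$, of relative dimension at most $6$, with Betti
numbers $b_n$. Then $\#X(\F_q)=\sum_i b_{2i}q^i$ for every prime power $q$.
\end{cor}

\begin{proof}
Theorem~\ref{thm:main} applies in every degree. For odd $q$, use the trace formula in
$2$-adic cohomology. For even $q$, use the trace formula in crystalline cohomology and
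the comparison theorem.
\end{proof}

We conclude with hypersurfaces. Chenevier \cite{Ch} asks whether there exist
$n,d\ge3$ and a hypersurface of degree $d$ in $\PP^{n-1}_{\Z}$ which is smooth over $\Z$.
Assuming the Hasse--Weil conjecture, he shows that this would require $n(d-2)/d>555$.
Without that conjecture we obtain the following.

\begin{cor}\label{cor:hyp}
Let $n,d\ge3$, and suppose that $n-2\lceil n/d\rceil\le6$. Then no hypersurface of degree
$d$ in $\PP^{n-1}_{\Z}$ is smooth over $\Z$. This applies to all $d\geq 3$ when $n\le8$,
to quartics when $n\le14$, and to cubics when $n\le20$ or $n=22$.
\end{cor}

\begin{proof}
By Griffiths, the primitive part of $h^{p,n-2-p}$ is the number of ways of writing
$(p+1)d$ as an ordered sum of $n$ integers between $1$ and $d-1$ (see
\cite[\S2.1]{Ch}). The least $p$ for which it is nonzero is $\lceil n/d\rceil-1$. So the
largest value of $|i-j|$ with $h^{i,j}\ne0$ is $n-2\lceil n/d\rceil$. By
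Theorem~\ref{thm:main} this must be zero, which forces $(n,d)=(4,3)$. But then, by
Corollary~\ref{cor:count}, our cubic surface has $1+7\cdot2+4=19$ points over $\F_2$,
whereas $\PP^3$ has only $15$.
\end{proof}

\end{document}
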